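\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{The Topological Tverberg Conjecture Holds in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The topological Tverberg conjecture asserts that under every continuous map from the $(r-1)(d+1)$-dimensional simplex to $\R^d$ the images of some $r$ pairwise disjoint faces have a common point. It is true when $r$ is a prime power, and for all other $r$ it is false in high dimensions. For these $r$, starting with $r=6$, the planar case has been open.

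We prove the conjecture for $d=2$ and all $r$. For $r\geq 5$ we show more: every drawing of $K_{3r-2}$ in general position has a vertex, or a crossing of two disjoint edges, such that the remaining vertices can be partitioned into triangles with odd winding number around it.

The proof uses no equivariant topology. Much as Gundert and Szedl\'ak did for Cheeger inequalities, we compare the distance of a cochain from the coboundaries with the size of its coboundary in the complete complex. We measure both by matching numbers.
\end{abstract}

\section*{Introduction}
Sufficiently many points can always be divided into groups that overlap. By Tverberg's theorem \cite{Tverberg}, proved for the plane by Birch \cite{Birch}, any $(r-1)(d+1)+1$ points in $\R^d$ can be partitioned into $r$ sets whose convex hulls intersect. This is a statement about affine maps from the simplex $\Delta_{(r-1)(d+1)}$ to $\R^d$. The \emph{topological Tverberg conjecture}, which goes back to B\'ar\'any, asks for the same conclusion for all continuous maps. See the surveys \cite{BaranySoberon,Skopenkov} for its history.

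The following was shown for primes by B\'ar\'any, Shlosman and Sz\H{u}cs, and for prime powers by \"Ozaydin and by Volovikov.

\begin{theorem}[\cite{BSS,Ozaydin,Volovikov}]\label{thm:known}
Let $r$ be a prime power. For every continuous map $\Delta_{(r-1)(d+1)}\to\R^d$ there are $r$ pairwise disjoint faces whose images have a common point.
\end{theorem}

For all other $r$ the conjecture fails when $d$ is large. Frick \cite{Frick} obtained the first counterexamples by combining work of \"Ozaydin and of Mabillard and Wagner \cite{MabillardWagner} with a reduction found by Gromov \cite{Gromov} and by Blagojevi\'c, Frick and Ziegler \cite{BFZ}. Counterexamples exist for all $d\geq 2r+1$ \cite{AMSW}. In the plane, however, the question has to our knowledge been open for every $r$ that is not a prime power. A preprint of Frick and Sober\'on \cite{FrickSoberon} addresses the weaker statement with $r(d+1)$ vertices, which in the plane means $3r$ instead of $3r-2$. We settle the planar case.

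\begin{theorem}\label{thm:main}
Let $r\geq 2$. For every continuous map $\Delta_{3r-3}\to\R^2$ there are $r$ pairwise disjoint faces whose images have a common point.
\end{theorem}

This follows from a statement that involves only the $1$-skeleton. With ``non-zero'' in place of ``odd'', it is the planar case of the \emph{Winding Number Conjecture} of Sch\"oneborn and Ziegler \cite{SZ}, stated for drawings in general position (see Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:odd}
Let $r\geq5$. Every drawing of $K_{3r-2}$ in the plane has one of the following:
\begin{enumerate}[label=\alph*)]
\item a vertex such that the other $3r-3$ vertices can be partitioned into triangles with odd winding number around it;
\item a crossing point of two disjoint edges such that the other $3r-6$ vertices can be partitioned into triangles with odd winding number around it.
\end{enumerate}
\end{theorem}

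\subsection*{Discussion of Results.}
\begin{enumerate}
\item One step of our proof resembles an idea of Gundert and Szedl\'ak \cite{GS}. For a real $1$-cochain $g$ of the complete complex on $n$ vertices, $\|\delta g\|^2$ is $n$ times the squared distance of $g$ from the coboundaries. They use this to trade a condition on the coset of $g$ for a count of triangles, which they carry out for $\Z_2$-cochains with bipartite support.

We make a similar trade with a different notion of size. The triangles with odd winding number around a point form a $\Z_2$-coboundary $\delta g$, and we need many \emph{disjoint} ones. Proposition~\ref{prop:minmax} turns their absence into a bound on the matching number of some cochain in the coset of $g$. The partite cochains of \cite{GS} reappear as the extremal cases. No eigenvalue bound is used.

\item Studying a map through the family of cocycles attached to the points of the target is due to Gromov \cite{Gromov}; see \cite{MW} for an exposition and for the connection with Seidel switching. From matching theory we use the theorems of Hall and of Gallai and Edmonds.

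\item The proof has three steps. In a counterexample, a bound on the matching number propagates along all edges of the drawing. It then spreads over the plane, apart from regions of three explicit kinds, which can be removed by modifying the drawing. Finally, a bound that holds everywhere yields a non-trivial double cover of the plane.

\item The argument depends on the structure of matchings in graphs, and it says nothing about $3\leq d\leq 2r$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\paragraph{Cochains and States.}
Let $W$ be a finite set; its $2$-element subsets are called \emph{edges}. We write $A+w$ and $A-w$ for $A\cup\{w\}$ and $A\setminus\{w\}$. A \emph{cochain} is a map $g\colon\binom W2\to\Z_2\cup\{*\}$, where the \emph{star} $*$ stands for an undefined value and $*+c=*$. Its \emph{support} is the graph of all edges with value $1$ or $*$. For $h\colon W\to\Z_2$ let $\delta h(uv)=h(u)+h(v)$. Passing from $g$ to $g+\delta h$ is called \emph{switching at} $h^{-1}(1)$. A \emph{state} is a class of cochains under switching.

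A triple is \emph{odd} if the values of its three edges sum to $1$. This depends only on the state, and an odd triple contains a support edge of every representative.

For a state $\sigma$ let $\sigma-U$ be its restriction to $W\setminus U$. In particular, $\sigma-e$ is obtained by deleting both endpoints of the edge $e$. Let $\sigma^e$ be the state obtained by giving $e$ the value $*$. A \emph{resolution} of $\sigma$ arises by replacing some stars by elements of $\Z_2$.

For a partition into blocks $A,B,\dots$ let $\kappa(A,B,\dots)$ be the cochain that is $1$ between different blocks and $0$ inside the blocks. Switching $\kappa(A,B,D)$ at $A$ isolates $A$ and leaves the complete bipartite graph between $B$ and $D$.

\paragraph{Matchings and Certificates.}
Let $\nu(g)$ be the matching number of the support of $g$, and let
\[
\mu(\sigma):=\min_{g\in\sigma}\nu(g).
\]
This number does not increase under restriction or resolution. Suppose that there are $j$ disjoint subsets of $W\setminus S$ of odd size such that every support edge leaving one of them ends in $S$. Then every matching misses at least $j-|S|$ vertices, so
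\begin{equation}\label{eq:tutte}
j-|S|\leq |W|-2\nu(g).
\end{equation}
A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching. We use the Gallai--Edmonds theorem in the following form \cite[Theorem~2.2.3]{Diestel}: every graph $G$ on $W$ with matching number $\nu$ has a vertex set $S$ such that $G-S$ has exactly $|W|-2\nu+|S|$ components, all of them factor-critical.

A \emph{$k$-certificate} of $\sigma$ is a triple $(g,S,\cC)$ where $g\in\sigma$, $S\subseteq W$, and $\cC$ is a partition of $W\setminus S$ into \emph{parts} of odd size, such that $g=0$ between different parts and
\begin{equation}\label{eq:cert}
|\cC|\geq |W|-2k+|S|,\qquad\text{or equivalently}\qquad |S|+\sum_{C\in\cC}\frac{|C|-1}{2}\leq k.
\end{equation}
By the above, $\sigma$ has a $k$-certificate if and only if $\mu(\sigma)\leq k$.

Throughout the paper $q=r-1\geq4$, and $V$ is a set of $3q+1$ vertices. A state $\sigma$ on $V$ is \emph{light} if $\mu(\sigma)\leq q$. An edge $e$ is \emph{safe} for $\sigma$ if $\mu(\sigma-e)\leq q-1$.

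\paragraph{Drawings.}
A \emph{drawing} consists of points $p_v\in\R^2=\mathbb C$ for $v\in V$ and of a polygonal path $\gamma_e$ from $p_u$ to $p_v$ for every edge $e=uv$. In a \emph{generalized drawing}, $\gamma_e$ may also contain finitely many closed polygons. We always assume general position: the points $p_v$ and all other corners are distinct, no three of them are collinear, and no point is interior to three segments. So a point other than the $p_v$ lies on at most two of the curves $\gamma_e$.

A \emph{frame} at a point $x$ is a choice of a square root $\theta_v$ of $p_v-x$ for each $v$. It defines a cochain $g$ as follows. If $x\in\gamma_{uv}$, then $g(uv)=*$. Otherwise continue $\sqrt{z-x}$ along the path, starting from $\theta_u$. Take $0$ if we arrive at $\theta_v$ and $1$ if not, and add the winding numbers around $x$ of the closed polygons of $\gamma_{uv}$, modulo $2$. Changing the frame switches $g$, so we obtain a state $\sigma_x$. The following properties are immediate.
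\begin{itemize}
\item In a drawing, the odd triples of $\sigma_x$ are the triangles with odd winding number around $x$.
\item If $y$ is close enough to $x$, then $\sigma_y$ is a resolution of $\sigma_x$.
\item Outside a large disc, $\sigma_x$ is the state of the zero cochain.
\item Adding the boundary of a compact polygonal region to $\gamma_e$ adds $1$ to $g(e)$ in the interior of the region and changes nothing outside the region.
\end{itemize}

\section{Different Notions of Size for a Cochain}\label{sec:size}
A state can be measured by $\mu(\sigma)$, which plays the role of the distance from the coboundaries. It can also be measured by the largest number of disjoint odd triples, which is the matching number of its coboundary in the complete complex. The second number is at most the first. We need the following converse.

\begin{proposition}\label{prop:minmax}
Let $k\geq3$ and let $\sigma$ be a state without stars on $3k$ vertices. If $\mu(\sigma)=k$, then the vertices can be partitioned into $k$ odd triples.
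\end{proposition}

This fails for $k=2$. The odd triples of a pentagon together with an isolated vertex form the six-vertex projective plane, which has no two disjoint triangles. This is why Theorem~\ref{thm:odd} is stated for $r\geq5$.

\begin{proof}
Choose $g\in\sigma$ with $\nu(g)=k$, let $G$ be its support, and take $S$ from the Gallai--Edmonds theorem. Then $s:=|S|\leq k$, and $G-S$ has $k+s$ components. For $u\in S$ and $i\in\Z_2$ let $N(u,i)$ be the set of components that contain a vertex $v$ with $g(uv)=i$.

These $2s$ sets satisfy Hall's condition. Indeed, a subfamily containing both $N(u,0)$ and $N(u,1)$ covers all $k+s\geq2s$ components. Any other subfamily has the form $(N(u,1))_{u\in J}$ after switching at some vertices of $J\subseteq S$. If it covered fewer than $|J|$ components, then \eqref{eq:tutte}, applied to $S\setminus J$ and the remaining components, would give $3k-2\mu(\sigma)>k$.

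So the sets have distinct representatives. In the component representing $N(u,i)$ choose a \emph{root} $v$ with $g(uv)=i$. Each $u\in S$ forms an odd triple with its two roots. In each of the other $k-s$ components choose an arbitrary root, and call these roots \emph{free}. Within each component, match all vertices except the root. This gives $k-s$ edges, and each forms an odd triple with any root from another component. By Hall's theorem, the free roots can be assigned to the edges in this way, unless all the edges lie in one component $C$ whose root is free. If $s\geq1$ we can avoid this: $C$ belongs to some $N(u,i)$ and can be made its representative.

It remains to treat $s=0$, where $G$ consists of $k-1$ isolated vertices and a component $C$ with $2k+1$ vertices. We are done if, for some choice of root and matching, the root forms an odd triple with a matching edge. So assume the opposite:
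\begin{itemize}
\item[($\diamond$)] For every matching of size $k$ in $C$, the missed vertex is adjacent to exactly one end of each matching edge.
\end{itemize}
Then $C$ is $k$-regular. Fix a vertex $z$ and a perfect matching $a_1b_1,\dots,a_kb_k$ of $C-z$, where the $a_i$ are the neighbors of $z$. Replacing $a_ib_i$ by $za_i$ shows that $b_i$ is adjacent to exactly one of $a_j,b_j$ for each $j\neq i$. Every $b_j$ therefore has a neighbor $b_i$, since otherwise $a_j$ would be adjacent to $z$ and to all of $b_1,\dots,b_k$.

Suppose that $b_j$ has two neighbors $b_i,b_l$. Replace $a_ib_i,a_jb_j$ by $za_i,b_ib_j$. The missed vertex $a_j$ is not adjacent to $b_l$, so it is adjacent to $a_l$. Now replacing $a_jb_j,a_lb_l$ by $a_ja_l,b_jb_l$ in the original matching contradicts ($\diamond$).

Hence the $b_i$ induce a perfect matching. As $k\geq3$, we may assume that it contains $b_1b_2$ and $b_3b_4$. The edges $za_4$, $b_1b_2$, $a_1b_3$, $a_2b_4$ and $a_lb_l$ for $l>4$ form a matching that misses $a_3$. But $a_3$ is adjacent to both $b_1$ and $b_2$, contrary to ($\diamond$).
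\end{proof}

\section{Examples}\label{sec:examples}
Place $q$ points near each corner of a triangle and one more point $w$ at its center, and draw all edges straight. Near $w$, the state of the other $3q$ points is that of $\kappa(A,B,D)$, where $A,B,D$ are the three clusters. The exceptional states in our proof are all close to this example. They belong to sets of states that we call \emph{patterns}. Each pattern comes with disjoint \emph{groups} of edges, on which the state may vary.

We say that $w$ is \emph{uniform} on a set $A$ if the values $g(wu)$, $u\in A$, are equal and are not $*$.

\begin{description}
\item[Type I.] Let $V=A\sqcup B\sqcup D\sqcup\{w\}$ with $|A|=|B|=|D|=q$. The pattern consists of the states with a representative $g$ that is $1$ between any two of the blocks $A,B,D$ and vanishes inside at least two of them. The groups are $\binom{A+w}2$, $\binom{B+w}2$ and $\binom{D+w}2$. The group of a block is \emph{clean} if $g$ vanishes inside the block and $w$ is uniform on it.

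\item[Type II.] Let $V=A\sqcup B\sqcup D$ with $|A|=q+1$ and $|B|=|D|=q$, and let $Q=\{a,a',b\}$ with $a,a'\in A$ and $b\in B$. There are four groups: each of the three edges of $Q$, and $\binom D2$. The pattern consists of the states with a representative $g$ that agrees with $\kappa(A,B,D)$ outside the groups.

\item[Type III.] Let $V=A\sqcup B\sqcup D\sqcup\{z\}$ with $|A|=|B|=|D|=q$, and let $Q=\{a,b,d\}$ with $a\in A$, $b\in B$ and $d\in D$. Each of the three edges of $Q$ is a group. The pattern consists of the states with a representative $g$ that agrees with $\kappa(A,B,D,\{z\})$ outside the groups.
\end{description}

In types II and III a group is \emph{clean} if $g$ agrees with $\kappa$ on it. The representative $g$ is unique, up to switching at $w$ in type I, so cleanness is well defined. A state is \emph{critical} in a pattern if it belongs to the pattern and no group is clean. Patterns are closed under resolution.

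\begin{lemma}\label{lem:basic}
Let $\sigma$ belong to a pattern $P$.
\begin{enumerate}[label=\alph*)]
\item If $\sigma$ is not critical in $P$, then $\sigma$ is light, or $P$ has type II or III and $\sigma$ belongs to a pattern of type I.
\item Every edge with value $*$ is safe. In type I, every edge at $w$ is safe.
\end{enumerate}
\end{lemma}

\begin{proof}
If switching isolates $q$ vertices, the support lies on $2q+1$ vertices and $\sigma$ is light. In the same way, $e$ is safe if switching isolates $q$ vertices in $\sigma-e$.

a) In type I the block of a clean group can be isolated. Consider type II. If $\binom D2$ is clean, then $D$ can be isolated. If $aa'$ is clean, switch at $A$. Then every support edge contains $b$ or lies in the set $(B\cup D)-b$ of size $2q-1$, so $\sigma$ is light. If $ab$ is clean, then $\sigma$ has type I with $w=a'$, and the case of $a'b$ is symmetric. In type III we may assume that $ab$ is clean. Then $\sigma$ has type I with $w=d$ and blocks $A$, $B$, $D-d+z$.

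b) Consider type I. An edge $e$ at $w$ misses two blocks, and one of them can be isolated in $\sigma-e$. If $e\subseteq D$ has value $*$, then $g$ vanishes inside $A$ and $B$. After switching at $A$, every support edge of $\sigma-e$ meets the set $(D\setminus e)+w$ of size $q-1$.

In types II and III let $e\subseteq Q$. The block of the third vertex of $Q$ has $q$ vertices outside $e$, and these can be isolated in $\sigma-e$. Finally, let $e\subseteq D$ in type II. After switching at $A$, every support edge of $\sigma-e$ meets $D\setminus e$ or lies in $Q$, so $\mu(\sigma-e)\leq(q-2)+1$.
\end{proof}

Conversely, a critical state has very few safe edges.

\begin{lemma}\label{lem:closed}
Let $\sigma$ be critical in a pattern $P$.
\begin{enumerate}[label=\alph*)]
\item If $P$ has type II or III, then $\sigma^e$ is critical in $P$ for every safe edge $e$. Moreover, $\sigma$ is not light and belongs to no pattern of type I.
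\item If $P$ has type I and $e$ is safe, then $\sigma^e$ is critical in $P$ or in a pattern of type II or III.
\end{enumerate}
\end{lemma}

We derive this from the next lemma, whose proof comes afterwards.

\begin{lemma}\label{lem:uniform}
Let $V=A\sqcup B\sqcup D\sqcup\{w\}$ with $|A|=|B|=|D|=q$. Let $g\in\sigma$ vanish inside $A$ and inside $B$. Let $g$ be $1$ between any two of $A,B,D$, except possibly on one edge $a^*b^*$ with $a^*\in A$ and $b^*\in B$. Let $e$ be a safe edge that meets $A$ and does not contain $w$. If $e$ misses $D$, assume also that $g(dd')\neq0$ for some edge $dd'\subseteq D$.
\begin{enumerate}[label=\alph*)]
\item The vertex $w$ is uniform on $B\setminus e$.
\item Suppose that $e$ meets $B$, that there is no exceptional edge, and that $w$ is uniform on neither $A$ nor $B$. Then $\sigma^e$ is critical in a pattern of type II or III.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:closed}]
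a) We show that every safe edge $e$ belongs to a group. In type II suppose that $a'\notin e$ and $e\not\subseteq D$. Apply Lemma~\ref{lem:uniform} with $w=a'$, blocks $A-a'$, $B$, $D$ and exceptional edge $ab$; the first two blocks play symmetric roles. Since $wa$ and $wb$ are not clean, $w$ is not uniform on any subset of a block that properly contains $\{a\}$ or $\{b\}$. So if $e$ meets $A-a'$ then $b\in e$, and if $e$ meets $B$ then $a\in e$. Hence $e=ab$. In the same way, $a\notin e$ and $e\not\subseteq D$ imply $e=a'b$. The only edge not covered by this is $aa'$, which is a group.

In type III use the same argument with $w=d$ and blocks $A$, $B$, $D-d+z$. It shows that a safe edge missing $d$ equals $ab$ or lies in $D+z$. An edge not contained in $Q$ misses two vertices of $Q$. If it were safe, it would by symmetry lie in two of the sets $A+z$, $B+z$, $D+z$, which is impossible.

So $\sigma^e$ is critical in $P$. Furthermore, the safe edges do not include all edges at any vertex, and they have matching number at most $q/2+1<q$. The first fact excludes type I by Lemma~\ref{lem:basic}. The second excludes $\mu(\sigma)\leq q$. Indeed, if $\nu(g)<q$ then all edges are safe, and if $\nu(g)=q$ then the edges of a maximum matching are safe.

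b) If $w\in e$, or if $e$ lies in a block and $g$ vanishes inside the other two, then $\sigma^e$ is critical in $P$. In all other cases we can name the blocks so that Lemma~\ref{lem:uniform} applies without an exceptional edge. Namely, if some block contains a support edge, call it $D$; otherwise $e$ joins two blocks, which we call $A$ and $D$. As $\sigma$ is critical, $w$ is uniform on neither $A$ nor $B$. So $e$ meets $B$ by part a) of that lemma, and part b) applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Choose $g'=g+\delta h$ on $V\setminus e$ with $\nu(g')\leq q-1$. In this proof ``support'' refers to $g'$, and the level sets of $h$ are called \emph{sides}. An edge with $g\neq0$ whose ends are on the same side is in the support. So is an edge with $g=0$ whose ends are on different sides.

Let $F\subseteq V\setminus(e+w)$ be a set of four vertices such that each block has $q-2$ vertices outside $e\cup F$. As $q-2\geq2$, these vertices can be partitioned into triples that meet all three blocks and do not contain the exceptional edge. The triples are odd, and hence
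\begin{equation}\label{eq:five}
F+w\text{ does not contain two disjoint support edges.}
\end{equation}
Let $A'$ be $A\setminus e$, with $a^*$ removed if there is an exceptional edge.

Suppose first that $e$ misses $B$. If $e$ meets $D$, choose $y\in A'$ and $y'\in D\setminus e$. Otherwise let $yy'=dd'$. In both cases $g(yy')\neq0$, and \eqref{eq:five} applies to $F=\{y,y',b,b'\}$ for all distinct $b,b'\in B$. Two of $y,y',b'$ are on the same side and form a support edge, so $g'(wb)=0$. If $b$ and $b'$ were on different sides, then $bb'$ would be in the support and $yy'$ would not. Then $y$ and $y'$ would be on different sides and could be matched to $b$ and $b'$, contrary to \eqref{eq:five}. So $B$ lies on one side, and $w$ is uniform on $B$.

Now let $e=ab$ with $a\in A$ and $b\in B$, and put $B'=B-b$. Then \eqref{eq:five} applies whenever $F$ consists of some $u\in A'$, some $v\in B'$ and two vertices of $D$. As before, we get $g'=0$ between $w$ and $D$. There are two cases.

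\emph{Case 1: $D$ lies on one side.} Then $dd'$ is in the support, so $g'(uv)=g'(wu)=g'(wv)=0$ for all $u\in A'$ and $v\in B'$. Thus $A'$ and $B'$ lie on opposite sides, and a) follows. For b) we may assume by symmetry that $B'$ is on the side of $D$. After switching $g$ at $w$ if necessary, $w$ is on the side of $A'$. Then $g$ agrees with $\kappa(A+w,B,D)$ except on $wa$, on $wb$ and inside $D$. This is a pattern of type II with $Q=\{w,a,b\}$.

\emph{Case 2: $D$ meets both sides.} By \eqref{eq:five}, no $u\in A'$ and $v\in B'$ can be matched to two vertices of $D$. Hence $A'\cup B'$ lies on one side, and this side contains exactly one vertex $z$ of $D$. As $uv$, $uz$ and $vz$ are support edges, $g'$ vanishes inside $D$, on $wv$ and on $wu$. Again a) follows. For b), put $w$ on the side of $D-z$. Then $g$ agrees with $\kappa(A,B,D-z+w,\{z\})$ except on $wa$ and $wb$. This is a pattern of type III with $Q=\{w,a,b\}$.

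In both cases the hypotheses of b) ensure that no group is clean in $\sigma^e$.
\end{proof}

\section{Comparing Two Certificates}\label{sec:compare}
For $i=1,2$ let $(g_i,S_i,\cC_i)$ be a $k_i$-certificate of a state $\sigma$ on $W$, where $n:=|W|\geq k_1+k_2+3$. Write $g_2=g_1+\delta h$ and put
\[
U:=W\setminus(S_1\cup S_2),\qquad X:=\{u\in U: h(u)=1\}.
\]
We are free to replace $h$ by $h+1$. Two vertices of $U$ form a \emph{separated pair} if they lie in different parts of $\cC_1$ and in different parts of $\cC_2$. Both cochains vanish on such a pair, so $h$ is constant on it.

In what follows $\{i,j\}=\{1,2\}$. Let $\tilde g_i$ be obtained from $g_i$ by switching at $S_i\cap h^{-1}(1)$. Then $\tilde g_i$ agrees with $g_i$ on $W\setminus S_i$ and with $g_j$ on $W\setminus(S_j\cup X)$. On $W\setminus(S_1\cap S_2)$ the cochains $\tilde g_1$ and $\tilde g_2$ differ by switching at $X$. Given a part $C_j\in\cC_j$, define
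\[
R_i:=S_i\setminus(S_j\cup C_j),\qquad T_i:=S_i\setminus R_i,\qquad \cA_i:=\{C\in\cC_i: C\subseteq C_j\setminus X\}.
\]
We write $s_i,\rho_i,t_i,\alpha_i$ for the sizes of $S_i,R_i,T_i,\cA_i$.

\begin{lemma}\label{lem:uncross}
\begin{enumerate}[label=\alph*)]
\item Every support edge of $\tilde g_i$ that leaves a member of $\cA_i$ ends in $T_i$.
\item If there is no separated pair, then $U$ lies in a single part of $\cC_1$ or of $\cC_2$.
\item If $h=0$ on one separated pair, then $h=0$ on all of them. If moreover $X\neq\emptyset$, there are parts $C_1\in\cC_1$ and $C_2\in\cC_2$ with $X\subseteq C_1\cap C_2$ and $U\subseteq C_1\cup C_2$.
\item For the parts in c), the members of $\cA_1$ and $\cA_2$ are pairwise disjoint, and every support edge of $\tilde g_1$ that leaves one of them ends in $X\cup T_1\cup T_2$. Every part of $\cC_i$ other than $C_i$ belongs to $\cA_i$ or meets $R_j$, so that
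\begin{equation}\label{eq:alpha}
\alpha_i\geq n-2k_i-1+s_i-\rho_j.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
a) On the edges from a member of $\cA_i$ to the rest of $W\setminus S_i$ we have $\tilde g_i=g_i=0$. On its edges to $R_i$ we have $\tilde g_i=g_j=0$.

b) Call the parts of $\cC_1$ rows and those of $\cC_2$ columns. Two vertices of $U$ in different rows share a column. Any third vertex differs in its row from one of them, so it lies in that column too.

c) Let $u,u'$ be separated with $h=0$. A vertex of $X$ is separated from neither, so it lies in the row of one and in the column of the other. Suppose that both possibilities occur. Then $X$ contains a separated pair, and the same argument confines $U\setminus X$ to the same two rows and two columns. But at most $s_2$ rows and at most $s_1$ columns miss $U$. By \eqref{eq:cert}, $U$ thus meets at least $2(n-k_1-k_2)\geq6$ rows and columns in total, a contradiction. So if $X\neq\emptyset$, it lies in one row $C_1$ and one column $C_2$, and it contains no separated pair. A vertex of $U\setminus X$ is not separated from the vertices of $X$, and hence lies in $C_1\cup C_2$.

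d) The members of $\cA_i$ lie in $C_j\setminus C_i$, which gives disjointness. The statement on edges follows from a), since $\tilde g_1=\tilde g_2$ away from $X\cup T_1\cup T_2$. A part of $\cC_i$ other than $C_i$ that misses $R_j$ lies in $U\setminus C_i\subseteq C_j\setminus X$. Now \eqref{eq:alpha} follows from \eqref{eq:cert}.
\end{proof}

The next lemma lets us carry a bound on $\mu$ across an edge of a drawing.

\begin{lemma}\label{lem:glue}
Let $k\geq3$, let $\sigma$ be a state on $n$ vertices, and let $e$ be an edge. Assume that $\mu(\sigma)\leq k$ and $\mu(\sigma-e)\leq k-1$.
\begin{enumerate}[label=\alph*)]
\item If $n=3k+2$, then $\mu(\sigma^e)\leq k$.
\item If $n=3k+1$ and $k=q$, then $\sigma^e$ is light or belongs to a pattern of type I or II.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(g_1,S_1,\cC_1)$ be a $k$-certificate of $\sigma$. A $(k-1)$-certificate of $\sigma-e$ extends to a $(k+1)$-certificate $(g_2,S_2,\cC_2)$ of $\sigma$ with $e\subseteq S_2$. Put $m:=n-2k-2$, so that $m=k$ in a) and $m=k-1$ in b). Then
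\[
|\cC_1|\geq m+2+s_1,\qquad|\cC_2|\geq m+s_2,\qquad s_1\leq k,\qquad 2\leq s_2\leq k+1.
\]
Assume that $\mu(\sigma^e)>k$. Then the right-hand side of \eqref{eq:tutte} is at most $m$ for every representative of $\sigma^e$. As $e$ is disjoint from $U$, Lemma~\ref{lem:uncross}a) gives
\begin{equation}\label{eq:upper}
\alpha_i\leq m+t_i=m+s_i-\rho_i
\end{equation}
for every choice of $C_j$ and for both choices of $h$.

If $h$ is constant on $U$, we may take $X=\emptyset$. Then both certificates apply to $\tilde g_1$. Its support has matching number at most $k$, and at most $k-1$ after deleting the ends of $e$. This gives $\mu(\sigma^e)\leq k$. So $h$ is not constant on $U$, and Lemma~\ref{lem:uncross} leaves three cases.

\emph{Case 1: $U$ lies in a part $C_2\in\cC_2$.} The other parts of $\cC_2$ lie in $R_1$, so $k\geq s_1\geq\rho_1\geq m+s_2-1\geq k$. Hence $s_1=\rho_1=k$, $m=k-1$ and $s_2=2$. Then all parts of $\cC_1$ are singletons and $|U|=2k-1$. For one choice of $h$ we get $\alpha_1\geq k$, contrary to \eqref{eq:upper}.

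\emph{Case 2: $U$ lies in a part $C_1\in\cC_1$.} Now $\rho_2\geq|\cC_1|-1\geq m+1+s_1$. By \eqref{eq:upper}, each of the two level sets $U_0,U_1$ of $h$ in $U$ contains at most $s_2-s_1-1$ parts of $\cC_2$. Every other part of $\cC_2$ meets $S_1$ or meets both level sets. By \eqref{eq:cert}, at most $k+1-s_2$ parts are not singletons. Hence
\[
m+s_2\leq|\cC_2|\leq2(s_2-s_1-1)+s_1+(k+1-s_2)=k-1+s_2-s_1.
\]
So we are in b), $S_1=\emptyset$, and all these estimates are equalities. In particular $R_2$ consists of $k$ singleton parts of $\cC_1$, which are isolated in $g_1$.

If $s_2=k+1$, write $S_2=R_2+w$. Then $U_0$ and $U_1$ consist of $k$ singleton parts of $\cC_2$ each. If $s_2=k$, they contain $k-1$ singleton parts each, and the remaining three vertices of $U$ form a part $Q$ that meets both. Outside $\binom Q2$, the restriction of $g_1$ to $U$ is the complete bipartite graph between $U_0$ and $U_1$. Switching at $R_2$ and recalling $e\subseteq S_2$, we see that $\sigma^e$ has type I in the first case and type II in the second, with $D=R_2$.

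\emph{Case 3: there are $X\neq\emptyset$, $C_1$ and $C_2$ as in Lemma~\ref{lem:uncross}c).} By \eqref{eq:alpha},
\[
\alpha_1\geq m+1+s_1-\rho_2,\qquad\alpha_2\geq m-1+s_2-\rho_1.
\]
Comparing with \eqref{eq:upper} gives $\rho_2=\rho_1+1$ and equality throughout. Thus $\alpha_i=m+t_i$, and every part of $\cC_i$ outside $\cA_i\cup\{C_i\}$ contains exactly one vertex of $R_j$. Lemma~\ref{lem:uncross}d) and \eqref{eq:tutte} give
\begin{equation}\label{eq:third}
|X\cup T_1\cup T_2|\geq\alpha_1+\alpha_2-m=m+t_1+t_2.
\end{equation}
Counting vertices, with one vertex for each member of $\cA_1\cup\cA_2$, we obtain
\[
n\geq\alpha_1+\alpha_2+|X\cup T_1\cup T_2|+\rho_1+\rho_2\geq3m+2t_1+2s_2-1\geq3m+3.
\]
In a) we have $n=3m+2$, so a) is proved. In b) we have $n=3m+4$, so $t_1=0$ and $S_2=e$. Moreover, all parts other than $C_1$ and $C_2$ are singletons, since a larger one would contain two uncounted vertices. As $t_2+\rho_1=1$, this gives $|C_1\cap C_2|=k$. The set $R_1\cup R_2$ has odd size, and $\tilde g_1$ vanishes between it and $U\setminus X$. Counting it as one more odd set improves \eqref{eq:third} to $|X|\geq k$. Hence $X=C_1\cap C_2$.

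Let $A=W\setminus(S_1\cup C_1)$ and $B=W\setminus(S_2\cup C_2)$. The vertices of $A$ are isolated in $\tilde g_1$ on $W\setminus S_1$, and those of $B$ are isolated in $\tilde g_2$ on $W\setminus S_2$. So on $A\cup B\cup X$ the cochain $\tilde g_1$ is the complete bipartite graph between $B$ and $X$, except inside $X$ and between $R_1$ and $R_2$. Switch it at $A$. If $t_2=1$, then $|A|=|B|=k$, and $\sigma^e$ has type I with $\{w\}=T_2$. If $\rho_1=1$, then $|A|=k+1$ and $|B|=k$, and $\sigma^e$ has type II with $Q=R_1\cup R_2$.
\end{proof}

\section{The Result for Drawings with Only Light States}\label{sec:light}

\begin{proposition}\label{prop:light}
In every generalized drawing there is a point $x$ such that $\sigma_x$ is not light.
\end{proposition}

Suppose that $\sigma_x$ is light. A \emph{certified frame} at $x$ is a triple $c=(\theta|_{V\setminus S},S,\cC)$, where $\theta$ is a frame whose cochain forms a $q$-certificate with $S$ and $\cC$. Let $\cF_x$ be the set of these. If $x=p_v$, then all edges at $v$ have value $*$, so $v\in S$. Hence the square roots in a certified frame are non-zero.

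Given $c_1,c_2\in\cF_x$, we use the notation of Section~\ref{sec:compare} with $k_1=k_2=q$, where $h(u)=1$ if the two frames differ at $u$. We call $c_1$ and $c_2$ \emph{comparable} if there is a separated pair. In that case let $\varepsilon_0$ be the value of $h$ on the separated pairs, and define $X$ using $h+\varepsilon_0$. If $X\neq\emptyset$, then \eqref{eq:alpha} gives
\begin{equation}\label{eq:small}
\alpha_i\geq q+s_i-\rho_j,\qquad\alpha_1+\alpha_2\geq2q+t_1+t_2,\qquad|X\cup S_1\cup S_2|\leq q+1.
\end{equation}
For comparable $c_1,c_2$ we define
\[
\varepsilon(c_1,c_2):=\begin{cases}\varepsilon_0+1&\text{if }|X|=q+1,\\ \varepsilon_0&\text{otherwise.}\end{cases}
\]
An \emph{orientation} at $x$ is a map $o\colon\cF_x\to\Z_2$ with $o(c_1)+o(c_2)=\varepsilon(c_1,c_2)$ for all comparable $c_1,c_2$.

\begin{lemma}\label{lem:orient}
If $\sigma_x$ is light, then there are exactly two orientations at $x$.
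\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
Suppose that all states are light. For $y$ in a small disc around $x$, continuation of square roots embeds $\cF_x$ into $\cF_y$. This preserves comparability and $\varepsilon$, which depend only on the $S_i$, the $\cC_i$ and $h|_U$. The two orientations at a point differ by the constant $1$, so restriction is a bijection from the orientations at $y$ to those at $x$. The orientations thus form a double cover of the plane, which must be trivial.

Fix a disc containing the drawing, and let $x$ run once around a circle surrounding it. A branch of $\sqrt{z-x}$ on the disc gives a frame with cochain $0$. With $S=\emptyset$ and singleton parts, this is a certified frame $c$. After one turn it returns as the certified frame $c'$ with all roots negated, and $\varepsilon(c,c')=1$. So the two orientations are exchanged, a contradiction.
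\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orient}]
Write $\sigma=\sigma_x$. A \emph{splitting} of $\sigma$ is a partition $V=A\sqcup B\sqcup D$ with $|A|=|B|=q$ such that some representative agrees with $\kappa(A,B,D)$ outside $\binom D2$. A comparable pair with $|X|=q+1$ gives a splitting with $D=X$. Indeed, by \eqref{eq:small} we then have $S_1=S_2=\emptyset$, and $\cA_i$ consists of $q$ vertices that are isolated in $g_i$.

\emph{Incomparable pairs.} If $c_1,c_2$ are not comparable, we may assume that $U$ lies in one part of $\cC_1$. Then $q+1+s_1\leq|\cC_1|\leq1+s_2\leq q+1$. So $S_1=\emptyset$, the set $S_2$ consists of $q$ singleton parts of $\cC_1$, and all parts of $\cC_2$ are singletons. In particular, neither certificate is a $(q-1)$-certificate. The cochain $g_1$ is the complete bipartite graph between the level sets $U_0,U_1$ of $h$ in $U$, where we may assume $|U_1|\leq q<|U_0|$. Hence either $\mu(\sigma)<q$, or $|U_1|=q$ and $\sigma$ has a splitting.

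The frame of $c_1$, with $S=U_1$ and singleton parts, is a certified frame comparable to both $c_1$ and $c_2$. So comparability connects $\cF_x$, and there are at most two orientations. If $o$ is an orientation, so is $o+1$. It remains to find one.

\emph{Case 1: $\sigma$ has a splitting.} For any splitting, $A$ is the full set of isolated vertices of some representative, and so is $B$. Two representatives with a common isolated vertex are equal. So the sets $A,B$ of all splittings are pairwise equal or disjoint, and there are at most three of them. Hence some vertex $w$ lies in the block $D$ of every splitting.

The set $V-w$ can be partitioned into $q$ odd triples, so $\mu(\sigma-w)\geq q$. In particular $w\notin S$ for every certified frame. Consider a comparable pair. If $|X|=q+1$, then $w\in X$. Conversely, let $w\in X$. Then Lemma~\ref{lem:uncross}d) and \eqref{eq:tutte}, applied to $\sigma-w$, give
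\[
\alpha_1+\alpha_2-(|X|-1+t_1+t_2)\leq q,
\]
so $|X|=q+1$ by \eqref{eq:small}. In either case $\varepsilon(c_1,c_2)=1$ if and only if the two frames differ at $w$. Thus the choice of square root at $w$ defines an orientation.

\emph{Case 2: $\sigma$ has no splitting.} Then $|X|\leq q$ and $\varepsilon=\varepsilon_0$ for all comparable pairs. Let $c_0$ come from a $\mu(\sigma)$-certificate. By our description of incomparable pairs, $c_0$ is comparable to every $c\in\cF_x$, and we put $o(c):=\varepsilon(c_0,c)$. We have to show that $\varepsilon(c_1,c_2)+\varepsilon(c_2,c_3)+\varepsilon(c_1,c_3)=0$ for pairwise comparable $c_1,c_2,c_3$.

Suppose not, and let $X_{ij}=X_{ji}$ be the set $X$ of the pair $c_i,c_j$. At a vertex outside $S_1\cup S_2\cup S_3$, an even number of the three pairs of frames differ. Hence
\[
V=S_1\cup S_2\cup S_3\cup X_{12}\cup X_{13}\cup X_{23}.
\]
If none, one or two of the $X_{ij}$ are non-empty, then $s_i\leq q$ and \eqref{eq:small} bound $|V|$ by $3q$, $2q+1$ or $2q+2$, respectively. So all three are non-empty. Let $C_{ij}$ be the part of $\cC_i$ that contains $X_{ij}$. By \eqref{eq:small}, $|C_{ij}|\geq|X_{ij}|+q-s_i$.

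If $C_{12}\neq C_{13}$, then \eqref{eq:cert} gives $|C_{12}|+|C_{13}|\leq2(q-s_1)+2$. This forces $|X_{12}|=|X_{13}|=1$, and so $|V|\leq s_1+2+(q+1)\leq2q+3$, which is false. By symmetry, $C_{ij}=:C_i$ does not depend on $j$. Again by \eqref{eq:cert},
\[
\sum_{i=1}^3\bigl(|C_i|+2s_i\bigr)\leq3(2q+1)=2|V|+1.
\]
Every vertex contributes at least $2$ to the left-hand side. A vertex in two of the $S_i$ contributes at least $4$. A vertex in exactly one of them, say $S_1$, lies in $C_2\cup C_3$ by Lemma~\ref{lem:uncross}c) and contributes at least $3$. Hence $s_1+s_2+s_3\leq1$.

If this sum is $0$, the three sets $X_{ij}$ cover $V$. If, say, $s_1=1$, then at least $q+1$ vertices lie outside $S_1\cup C_1$, and all of them are in $X_{23}$. Both contradict $|X_{ij}|\leq q$.
\end{proof}

\section{The Main Results}

\subsection{Proof of Theorem~\ref{thm:odd}}
We call a generalized drawing \emph{tame} if every edge $e$ is safe for $\sigma_x$ at all points $x\in\gamma_e$, and $\mu(\sigma_{p_v}-v)\leq q-1$ for every vertex $v$.

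\begin{lemma}\label{lem:tame}
A drawing that satisfies neither a) nor b) of Theorem~\ref{thm:odd} is tame.
\end{lemma}

\begin{lemma}\label{lem:surgery}
Every tame drawing can be modified to a generalized drawing in which all states are light.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By the two lemmas, a counterexample would yield a generalized drawing in which all states are light. This contradicts Proposition~\ref{prop:light}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Put $k=q-1\geq3$ and let $x$ move along the path $\gamma_e$. The state $\sigma_x-e$ has $3k+2$ vertices, and it changes only at crossings with edges $e'$ disjoint from $e$. Let $\tau$ be this state just before such a crossing, and suppose that $\mu(\tau)\leq k$. The state $\tau-e'$ has no stars and, as b) fails, no partition into odd triples. So $\mu(\tau-e')\leq k-1$ by Proposition~\ref{prop:minmax}. Lemma~\ref{lem:glue}a) now gives $\mu(\tau^{e'})\leq k$, so the bound holds at the crossing and after it. Hence, if $e$ is safe at one point of $\gamma_e$, it is safe at all of them.

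Suppose that this is the case for $e$, and let $v\in e$. Then $\mu(\sigma_{p_v}-v)\leq\mu(\sigma_{p_v}-e)+1\leq q$. As a) fails, Proposition~\ref{prop:minmax} improves this to $\mu(\sigma_{p_v}-v)\leq q-1$. So all edges at $v$ are safe at $p_v$, and therefore along their paths.

Some edge is safe at a point of its path: take a boundary point of the unbounded region that lies on only one path. Since the complete graph is connected, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surgery}]
Safe edges remain safe under resolution. So every tame generalized drawing has the following property.
\begin{itemize}
\item[($\dagger$)] If $y$ is close enough to $x$, then $\sigma_x$ arises from $\sigma_y$ by a sequence of steps $\sigma\mapsto\sigma^e$ in which $e$ is safe for $\sigma$.
\end{itemize}

\emph{Step 1: every state is light or belongs to a pattern.} The set of points where this holds is open and non-empty. By Lemma~\ref{lem:basic}a), the state at such a point is light or is critical in some pattern. By ($\dagger$) and Lemmas~\ref{lem:glue}b) and~\ref{lem:closed}, the set is also closed. Hence it is the whole plane.

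\emph{Step 2: removing the critical points of one pattern.} Consider a tame generalized drawing and a pattern $P$. Let $O$ be the bounded open set of points whose state belongs to $P$, and let $K\subseteq O$ be the set of points whose state is critical in $P$. Assume that $K$ is closed. We modify the drawing so that it stays tame, the states outside $O$ do not change, and all states in $O$ become non-critical members of $P$.

The set $O$ contains no point $p_v$. Indeed, all edges at $v$ have value $*$ there, so $P$ would have type I with $w=v$. Then $V-v$ could be partitioned into $q$ odd triples, contrary to tameness.

Let $E_1,E_2,E_3$ be the groups of $P$, leaving out $\binom D2$ in type II. Let $O_i$ be $O$ without the curves $\gamma_e$, $e\in E_i$. By general position, the three open sets $O_i$ cover $O$. As $K$ is compact, there are compact polygonal regions $L_i\subseteq O_i$ whose interiors cover $K$.

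For $x\in O_i$ we define a set $M_i(x)\subseteq E_i$ such that adding $1$ on these edges makes $E_i$ clean. In types II and III it consists of the edges on which $g$ differs from $\kappa$. In type I, fix a vertex $u_i$ in the block of $E_i$. Then $M_i(x)$ consists of the edges inside the block with value $1$ and the edges $wu\in E_i$ with $g(wu)\neq g(wu_i)$. The set $M_i(x)$ is locally constant on $O_i$, and it is empty where $E_i$ is clean.

For each component $L$ of $L_i$ and each edge $e$ in the corresponding set $M_i$, add to $\gamma_e$ the boundary of a small connected polygonal neighborhood of $L$ in $O_i$. Choose these neighborhoods in general position, and disjoint for different components of $L_i$.

Afterwards $E_i$ is clean on $L_i$, and every group is still clean wherever it was clean before. The states in $O$ remain in $P$, because only edges of the groups were changed and, in type I, an edge inside a block was changed only where its value was $1$. So no point of $O$ is critical in $P$. The new drawing is tame by Lemma~\ref{lem:basic}b).

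\emph{Step 3: treating all patterns.} For a pattern of type II or III, the set $K$ is always closed, by ($\dagger$) and Lemma~\ref{lem:closed}a). Apply Step 2 to these finitely many patterns in turn. By Lemma~\ref{lem:basic}a), each application leaves in its set $O$ only states that are light or belong to a pattern of type I. By Step 1, all states are of this kind in the end.

As long as all states are of this kind, Lemma~\ref{lem:closed}a) shows that none of them is critical in a pattern of type II or III. Then ($\dagger$) and both parts of Lemma~\ref{lem:closed} show that $K$ is closed for every pattern of type I. Apply Step 2 to these patterns in turn. Each application makes all states in its set $O$ light and changes no others. In the end all states are light.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cases $r=2,3,4$ are covered by Theorem~\ref{thm:known}. Let $r\geq5$ and suppose that $f\colon\Delta_{3r-3}\to\R^2$ is a counterexample. By compactness there is $\eta>0$ such that no point is within distance $\eta$ of the images of $r$ pairwise disjoint faces. Approximate $f$ on the $1$-skeleton by a drawing, with error less than $\eta$.

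If a triangle of the drawing has odd winding number around $x$, then $x$ is within distance $\eta$ of the image of the corresponding $2$-face. Otherwise the triangle could be moved along straight lines to the image of the boundary of that face, and then contracted in the image of the face, without meeting $x$. Theorem~\ref{thm:odd} therefore gives a point within distance $\eta$ of the images of $r$ pairwise disjoint faces: either a vertex and $r-1$ triangles, or two edges and $r-2$ triangles. This contradicts the choice of $\eta$.
\end{proof}

\end{document}
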